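\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}

\title[Polynomial potentials without islands]{Polynomial potentials without islands: Bernoulli energy levels for classical Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motion of a particle in a polynomial potential well can be ergodic, and in fact Bernoulli, on a whole energy level. Such a level contains no elliptic island, however small. Near suitable models, our method reduces the Bernoulli property to finitely many scalar equations on the potential. It is applied twice. In the plane, the polynomials of large degree with the symmetries of the square contain a hypersurface of potentials having a Bernoulli level diffeomorphic to $S^3$. On the torus there is an open set of smooth potentials each of which has a Bernoulli level.
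\end{abstract}

\maketitle

\section{Introduction}

An elliptic periodic orbit which satisfies the hypotheses of the KAM theorem is surrounded by an island of invariant tori, and one island, however small, prevents ergodicity. We study whether islands can be avoided altogether in a classical system with two degrees of freedom,
\begin{equation}\label{eq:ham}
H(q,p)=\tfrac12(p_1^2+p_2^2)+V(q),\qquad \dot q=p,\qquad \dot p=-\nabla V(q),
\end{equation}
where $q$ belongs to the plane or to a flat torus. A compact regular level $\{H=E\}$ carries the Liouville probability measure. The level is called \emph{Bernoulli} if the time-$t$ maps of the flow, $t\neq0$, are isomorphic to Bernoulli shifts. The flow is then ergodic and mixing, and it has the K-property and positive entropy.

Ergodic examples are classical if singularities are allowed. They include dispersing billiards \cite{Si} and periodic potentials with Coulomb centres \cite{Kn}. For smooth potentials the matter is more delicate. Smoothing a dispersing billiard can create islands \cite{Do2,TR}, and generic Hamiltonians are not ergodic \cite{MM}. Donnay and Liverani \cite{DL} did construct smooth ergodic potentials on the torus, as sums of carefully shaped radial functions with compact support.

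The standard models of chaos, however, are polynomial potentials in the plane, and the best known candidates turned out to have islands. The Yang--Mills potential $q_1^2q_2^2$ was proposed as a K-system \cite{Sa}, until Dahlqvist and Russberg \cite{DR} found a stable orbit numerically. The quartic wells $q_1^4+cq_1^2q_2^2+q_2^4$ are a common test case in quantum chaos \cite{BTU}. For one of them, in which about $95\%$ of a Poincar\'e section looks chaotic, Kapela and Sim\'o \cite{KS} proved that there are KAM stable orbits inside the chaotic zones. One of their islands has an area of about $7\times10^{-6}$. This raises the question whether a polynomial well must always hide an island somewhere. As far as we know, no polynomial potential, and no smooth potential well in the plane, has been shown to have an ergodic compact energy level.

Our purpose is to show that such potentials exist and that they are not very exceptional. We prove that, near certain smooth models, a level is Bernoulli as soon as finitely many scalar equations hold (Theorem~\ref{th:crit}). Finitely many equations can be solved within the polynomials.

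The first application is to the plane. For every large even $d$ there is a polynomial $V$ of degree $d$, with the same symmetries as the quartic wells and tending to $+\infty$ at infinity, which has a Bernoulli level diffeomorphic to $S^3$. These polynomials fill a hypersurface in the space of symmetric polynomials of degree at most $d$ (Theorem~\ref{th:poly}). So a one-parameter family of symmetric wells can contain an ergodic level in a persistent way.

The second application is to periodic potentials. Here there is only one equation, and it can be solved by choosing the energy. We obtain a non-empty \emph{open} set of smooth potentials on $\T^2$, each of which has a Bernoulli level (Theorem~\ref{th:torus}).

The closest earlier work is that of Donnay \cite{Do1} and of Burns and Gerber \cite{BG1}. They obtained ergodic geodesic flows on the sphere by gluing rotationally symmetric caps to a surface of negative curvature. Our models use this idea, together with the monotone rotation functions of \cite{DL}, and we add a piece which contains the zero velocity curve. Burns and Gerber reach analytic metrics by keeping a jet of the metric fixed along the entire boundary of each cap, which is an infinite set of conditions. The main new point here is that one scalar condition for each boundary curve is enough. For surface maps, stability under perturbations which fix finite jets at the singular points goes back to Gerber \cite{Ge}. The passage from continuous invariant directions to ergodicity follows the ideas of \cite{Pe,BG2,Ka}.

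Sections~\ref{sec:well} and~\ref{sec:torus} describe the two models. Section~\ref{sec:method} explains the method and proves the general criterion. The applications, and their limits, are in Section~\ref{sec:results}. No computer assistance is used.

\section{A family of potential wells}\label{sec:well}

Put $f=2(E-V)$ and write the energy level as $\Sigma_f=\{|p|^2=f(q)\}$. We identify $q$ with $z=q_1+iq_2$. Where $f>0$ the orbits are reparametrised geodesics of the Jacobi metric $f|dz|^2$. More generally, let $w=s+i\theta$ be a local conformal coordinate and write
\begin{equation}\label{eq:F}
f\,|dz|^2=\lambda F(s,\theta)\,|dw|^2
\end{equation}
with a constant $\lambda>0$. After dividing the momenta by $\sqrt\lambda$ and changing time smoothly, the orbits on $\Sigma_f$ are those of $\frac12(p_s^2+p_\theta^2-F)$ on its zero level. This is valid also where $F$ vanishes. We can therefore construct the metric first and read off the potential afterwards.

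\subsection{Walls and caps}

For $\kappa\in\{0,1\}$ define $F_\kappa(s)$ through an auxiliary variable $\sigma$, with $\sigma<1$ if $\kappa=1$:
\[
F_\kappa=1-\sigma^3,\qquad s=3\sigma-\tfrac{\kappa}{2}\log(1-\sigma^3).
\]
Since $ds/d\sigma>0$, these functions are smooth, and
\begin{equation}\label{eq:germ}
F_\kappa(s)=1-\tfrac1{27}s^3+O(s^5),\qquad F_\kappa'(s)<0\quad\text{for }s\ne0 .
\end{equation}
An \emph{end} is the half cylinder $s\ge0$, $\theta\in\R/2\pi\Z$, with the tensor $F_\kappa(s)|dw|^2$.

For $\kappa=0$ we call it a \emph{wall}. Then $F_0=1-s^3/27$ has a simple zero at $s=3$, which will be the zero velocity curve.

For $\kappa=1$ we call it a \emph{cap}. In the coordinate $\zeta=e^{-w}$ one has $|\zeta|^2=F_1e^{-6(1-F_1)^{1/3}}$. Hence $F_1/|\zeta|^2$ is a smooth positive function of $|\zeta|^2$ near $0$. Adding the point $\zeta=0$ turns the cap into a smooth Riemannian disc.

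\begin{lemma}\label{le:end}
Every orbit which meets the region $s>0$ of an end enters and leaves it in finite time, crossing $s=0$ transversally. If it enters at $\theta$ with $p_\theta=c\in(-1,1)$, then it leaves at $\theta+\Delta(c)$ with the same value of $p_\theta$, and $\Delta'(c)>0$.
\end{lemma}

\begin{proof}
The momentum $c$ is conserved and $\dot s^2=F_\kappa(s)-c^2$. By \eqref{eq:germ}, $s$ increases up to a simple zero of $F_\kappa-c^2$ and then returns. The only exception is $\kappa=1$, $c=0$, when the orbit is a meridian through the centre of the cap. For $0<c<1$, using $ds=3\,d\sigma-\kappa\,dF_\kappa/(2F_\kappa)$, we obtain
\[
\Delta(c)=2\int\frac{c\,ds}{\sqrt{F_\kappa-c^2}}=6B\,c\,(1-c^2)^{-1/6}+2\kappa\arccos c,
\]
where $B=\int_0^1(1-u^3)^{-1/2}du>1$. By symmetry and continuity the formula holds modulo $2\pi$ for all $|c|<1$. Therefore
\[
\Delta'(c)=6B\,(1-\tfrac23c^2)(1-c^2)^{-7/6}-2\kappa(1-c^2)^{-1/2}>0. \qedhere
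\]
\end{proof}

\subsection{The model well}\label{sec:glue}

Let $G$ be the symmetry group of the square. Let $P$ be a closed round disc with four round holes centred on the axes, invariant under $G$. Give $P$ the conformal metric of curvature $-1$ with geodesic boundary. It is the restriction of the Poincar\'e metric of the double of $P$, so it is $G$-invariant.

Near each boundary curve this metric has the form $e^{u(s)}|dw|^2$, where $s\le0$, $\theta\in\R/2\pi\Z$, $u''>0$ and $u'(0)=0$. The curvature of any metric of this form is $K=-\frac12e^{-u}u''$. By \eqref{eq:germ}, $(\log F_\kappa)''>0$ for small $s<0$.

Fix a small $s_1<0$. On $(s_1,0)$ replace $u''$ by a positive function with the same integral, equal to the old one near $s_1$ and to $(\log F_\kappa)''$ near $0$. Keep $u$ unchanged for $s\le s_1$. The new $u$ equals $\log F_\kappa+\log\lambda$ near $s=0$, for some $\lambda>0$. So an end, multiplied by $\lambda$, can be attached smoothly. We attach a cap to each hole and a wall to the outer boundary, respecting the symmetry. The following properties hold.

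\begin{itemize}
\item[(M1)] The curvature is negative in the interior of $P$.
\item[(M2)] On each end, and on a neighbourhood of its boundary curve $s=0$, the metric is $\lambda F_\kappa(s)|dw|^2$.
\item[(M3)] There is a hyperbolic closed geodesic in the interior of $P$.
\end{itemize}
For (M3), minimise length in a non-trivial free homotopy class which is not a multiple of a boundary curve. The minimiser cannot touch the boundary, which is geodesic, and it is hyperbolic by (M1).

Cut the wall at $s=4$. The resulting open Riemann surface is simply connected, and $G$ acts on it with a fixed point. By the uniformisation theorem it can be identified with a round disc, or with the plane, so that $G$ acts in the standard way. The tensor becomes $f_0(z)|dz|^2$, where $f_0$ is smooth and $G$-invariant. The set $D=\{f_0\ge0\}$ is a closed topological disc and $df_0\neq0$ on its boundary. Changing $f_0$ outside a neighbourhood of $D$, we may assume that it is defined on the plane, $G$-invariant, and negative outside $D$.

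This is the \emph{model well}. It has five ends, and $\Sigma_{f_0}$ is diffeomorphic to $S^3$.

\section{The periodic model}\label{sec:torus}

Now let $P$ be the square torus minus a round disc. Its Euler characteristic is $-1$, so it also has a conformal metric of curvature $-1$ with geodesic boundary. We modify this metric as in Section~\ref{sec:glue} and attach one cap. Properties (M1)--(M3) hold for the same reasons.

The surface obtained is a torus with a conformal automorphism of order four which has a fixed point. Hence it is conformally equivalent to $\T^2=\R^2/\Z^2$, and the metric is $f_0|dz|^2$ with $f_0$ smooth and positive. This is the \emph{periodic model}. It has one end. Its symmetry serves only to identify the lattice and will not be imposed on the perturbations.

\section{Preliminaries and the method}\label{sec:method}

\subsection{Notation and known results}

We denote by $X$ the Hamiltonian vector field on $\Sigma=\Sigma_f$, by $\phi^t$ its flow, and by $N=T\Sigma/\R X$ the normal bundle. The linearised flow acts on $N$ and preserves the area induced by the symplectic form. A change of time only reparametrises this action. The letter $C$ stands for various positive constants.

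We need the following facts of Pesin theory \cite{Pe,BP}. They concern a smooth flow without equilibria on a compact $3$-manifold which preserves a smooth probability measure and has, almost everywhere, one positive and one negative Lyapunov exponent.
\begin{itemize}
\item[(P1)] For almost every $z$, the points whose forward orbits approach that of $z$ exponentially fast form an immersed smooth curve $W^s(z)$. Backward orbits define $W^u(z)$ in the same way.
\item[(P2)] These families are absolutely continuous. A set of full measure contains almost every point of $W^u(z)$ for almost every $z$. The holonomy between two transversal curves along the surfaces $\bigcup_t\phi^tW^s(z)$, and its inverse, preserve null sets.
\item[(P3)] If every $L^2$ eigenfunction of the flow is constant, then the flow is Bernoulli.
\end{itemize}

We also use a form of the criterion of Sacker and Sell \cite{SS} and Selgrade \cite{Se}. We include its short proof.

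\begin{lemma}\label{le:SS}
Let $L^\tau$ be a continuous linear flow on a Euclidean plane bundle over a compact metric space. Assume that the determinants of the maps $L^\tau$ lie between two positive constants independent of $\tau$, and that no non-zero vector has a bounded orbit $\{L^\tau v:\tau\in\R\}$. Then the bundle is the sum of continuous invariant line bundles $E^s$ and $E^u$, which are contracted uniformly and exponentially in forward and in backward time respectively.
\end{lemma}

\begin{proof}
By compactness, if $T_n\to\infty$ and the segments $\{L^\tau v_n:|\tau|\le T_n\}$ are uniformly bounded, then $v_n\to0$. Applying this to segments normalised at their maximum, we get a constant $C$ such that
\begin{equation}\label{eq:max}
\|L^\tau v\|\le C\max(\|v\|,\|L^Tv\|)\qquad\text{whenever }0\le\tau\le T .
\end{equation}
Let $E^s$ be the set of vectors with bounded forward orbit. By the first remark these orbits tend to zero, so $\|L^\tau v\|\le C\|v\|$ on $E^s$ for $\tau\ge0$. Thus $E^s$ is closed. The same remark now gives a $T>0$ such that $\|L^Tv\|\le\frac12\|v\|$ on $E^s$.

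The fibres of $E^s$ have dimension at most one, because the determinants are bounded below. As the determinants are bounded above, each fibre of the plane bundle contains unit vectors $v_n$ with $\|L^nv_n\|$ bounded. By \eqref{eq:max}, a limit point of the $v_n$ lies in $E^s$. So $E^s$ is a closed, hence continuous, line bundle. The same holds for $E^u$, and $E^s\cap E^u=0$ by hypothesis.
\end{proof}

\subsection{The method}

Let $f_0$ be one of the two models and let $k$ be its number of ends. Let $M$ be the torus or, for the well, a closed round disc containing $D$ in its interior. Near the boundary curve of each end we keep the coordinate $w$ and the constant $\lambda$ of the model. Then any $f$ determines a function $F(s,\theta)$ by \eqref{eq:F}, and a variation $\delta f$ determines a variation $\delta F$.

\begin{theorem}\label{th:crit}
There are an integer $r$, a neighbourhood $\mathcal N$ of $f_0$ in $C^r(M)$, and $C^1$ functions $\mu_1,\dots,\mu_k$ on $\mathcal N$, one for each end, with the following properties.
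\begin{enumerate}
\item $\mu_j(f_0)=0$ and, in the coordinates of the $j$-th end,
\begin{equation}\label{eq:dmu}
d\mu_j(f_0)\,\delta f=\frac12\int_0^{2\pi}\partial_s\delta F(0,\theta)\,d\theta .
\end{equation}
\item If $f\in\mathcal N$ is $C^\infty$ and $\mu_1(f)=\dots=\mu_k(f)=0$, then the level $\Sigma_f$ is Bernoulli. It has $2k$ parabolic periodic orbits, and all its other periodic orbits are hyperbolic.
\end{enumerate}
\end{theorem}

The proof has four steps, which occupy the rest of this section.
\begin{enumerate}
\item Define $\mu_j$ so that $\mu_j=0$ keeps the boundary orbit of the $j$-th end parabolic.
\item Blow up the parabolic orbits and rescale time.
\item Prove that the rescaled system is uniformly hyperbolic.
\item Deduce the Bernoulli property for the original flow.
\end{enumerate}

\subsection{The parabolic orbits}\label{sec:par}

Fix an end and write $p$ for $p_s$. Near $s=p=0$, the orbits with $p_\theta>0$ can be parametrised by $\theta$. They are the solutions of the periodic Hamiltonian
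\[
h(s,p,\theta)=-\sqrt{F(s,\theta)-p^2}.
\]
For the model, $h=-1+\frac12p^2+\frac1{54}s^3+O_4(s,p)$.

Let $(s,p)\mapsto(\bar s,\bar p)$ be the time-$2\pi$ map. For the model its linear part at the origin is $(s,p)\mapsto(s+2\pi p,p)$. So for $f$ near $f_0$ we can solve $\bar s=s$ for $p=p(s)$. Put $g(s)=\bar p-p$ along this curve. The zeros of $g$ correspond to the fixed points, and at such a point the trace of the map is
\begin{equation}\label{eq:trace}
2+(\partial\bar s/\partial p)\,g'(s).
\end{equation}
For the model, $g(s)=-\pi s^2/9+O(s^3)$. Hence for $f$ near $f_0$ the function $g$ has a unique critical point near $0$. We define $\mu_j(f)$ to be the critical value. It is a $C^1$ function of $f\in C^r$ if $r$ is large. It vanishes exactly when there is a periodic orbit near $s=p=0$ with both multipliers equal to $1$.

For the model $\partial(\bar p-p)/\partial p$ vanishes at the origin. So the first variation of $\mu_j$ is that of $\bar p(0,0)$. The variational equation along $s=p=0$ gives $d(\delta p)/d\theta=\frac12\partial_s\delta F(0,\theta)$, and \eqref{eq:dmu} follows.

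From now on $f$ is smooth, close to $f_0$, and all the $\mu_j(f)$ vanish. Each end then gives a parabolic orbit, and by reversibility also the same orbit run backwards. For the latter we use $-\theta$ as time. Let $\Gamma$ be the union of these $2k$ orbits and put $U=\Sigma\setminus\Gamma$. The set $U$ is open, connected and invariant.

\begin{lemma}\label{le:nf}
Near each orbit of $\Gamma$ there are coordinates $(x,y,\theta)$ in which this orbit is $x=y=0$ and the nearby orbits are the solutions of
\[
\tfrac12y^2-\tfrac13x^3+R(x,y,\theta),\qquad
|\partial_x^i\partial_y^jR|\le C\rho^{\,7-2i-3j}\quad(i+j\le2),
\]
where $\rho=(x^6+y^4)^{1/12}$. The domain and the constant $C$ are uniform in $f$. As $f\to f_0$ in $C^\infty$, the coordinates converge in $C^\infty$ to those of the model, which are given by $(s,p)=-18(x,y)$.
\end{lemma}

\begin{proof}
Translate the periodic solution to the origin. Its monodromy matrix is unipotent and close to that of the model, so the two are conjugate by a matrix of $SL_2(\R)$ close to the identity. A periodic linear symplectic change close to the identity therefore reduces the quadratic part of $h$ to $\frac12p^2$.

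Give $s$ weight $2$ and $p$ weight $3$. The only monomial of degree at least $3$ and weight less than $7$ is $s^3$. Let $A(\theta)$ be its coefficient. The mean $\bar A$ is close to $1/54$. Let $A_1$ be the primitive of $A-\bar A$ with mean zero. The substitution $p\mapsto p-3A_1(\theta)s^2$ replaces $A(\theta)$ by $\bar A$, and all the other terms it creates have weight at least $7$.

Finally put $(s,p)=-(x,y)/(3\bar A)$ and multiply the Hamiltonian by $(3\bar A)^2$. The bounds follow from Taylor's formula, since $|x|\le\rho^2$ and $|y|\le\rho^3$. Each of these operations depends continuously on $f$.
\end{proof}

\subsection{The blow-up}

Near $\Gamma$ write $(x,y)=(\rho^2a,\rho^3b)$ with $a^6+b^4=1$, and introduce a new time by $d\tau=\rho\,d\theta$. A vector of $N$ is represented by a variation $(\xi,\eta)$ of $(x,y)$ at fixed $\theta$. Put
\[
\bar\xi=\rho^{1/2}\xi,\qquad\bar\eta=\rho^{-1/2}\eta,\qquad\|v\|^2=\bar\xi^2+\bar\eta^2 .
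\]
Let $\alpha=\frac12a^5b+\frac13a^2b^3$ and denote $d/d\tau$ by a prime. Lemma~\ref{le:nf} gives
\begin{equation}\label{eq:blow}
\begin{gathered}
(\log\rho)'=\alpha+O(\rho),\qquad a'=b-2\alpha a+O(\rho),\qquad b'=a^2-3\alpha b+O(\rho),\\
\begin{pmatrix}\bar\xi\\ \bar\eta\end{pmatrix}'=
\left[\begin{pmatrix}\alpha/2&1\\2a&-\alpha/2\end{pmatrix}+O(\rho)\right]
\begin{pmatrix}\bar\xi\\ \bar\eta\end{pmatrix}.
\end{gathered}
\end{equation}
The error terms are uniform in $\theta$ and in $f$.

Using a fixed partition of unity, extend $\rho$ to a smooth positive function on $U$, extend $\|\cdot\|$ to a smooth Euclidean norm on $N|_U$, and extend the change of time. Thus $d\tau=\varrho\,dt$, where $\varrho$ is continuous on $\Sigma$, smooth and positive on $U$, and comparable to $\rho$. Since $(\log\rho)'$ is bounded, the rescaled flow is complete on $U$, and
\begin{equation}\label{eq:tau}
\tau(z,t):=\int_0^t\varrho(\phi^{t'}z)\,dt'\longrightarrow\infty\qquad(t\to\infty)
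\end{equation}
uniformly for $z$ in compact subsets of $U$.

We compactify $U$ by adding one circle $\{a^6+b^4=1\}$ for each orbit of $\Gamma$. A sequence converges to a point of this circle if $\rho\to0$ and $(a,b)$ converges, whatever $\theta$ does. Call the resulting compact metrisable space $\hat\Sigma$. The bundle $N$ and its norm extend to $\hat\Sigma$ by means of $(\bar\xi,\bar\eta)$. Over the circles we define the motion by \eqref{eq:blow} without the error terms. This defines a linear flow $L^\tau$ over $\hat\Sigma$. Its determinants are bounded above and below, because $\bar\xi\wedge\bar\eta=\xi\wedge\eta$.

For $f$ near $f_0$ we identify $\Sigma_f$ with $\Sigma_{f_0}$ by a diffeomorphism which matches the coordinates of Lemma~\ref{le:nf} near $\Gamma$ and tends to the identity in $C^\infty$ as $f\to f_0$. Then the space $\hat\Sigma$ and the normed bundle do not depend on $f$.

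\begin{lemma}\label{le:cont}
The flow $L^\tau=L^\tau_f$ is continuous. Moreover, if $f_n\to f_0$ in $C^\infty$ and $v_n\to v$, then $L_{f_n}^\tau v_n\to L_{f_0}^\tau v$ for every $\tau$.
\end{lemma}

\begin{proof}
Let $v_n\to v$ and let $\tau$ range in a bounded interval. If $v$ lies over $U$, both claims follow from the continuous dependence of solutions on data and parameters. If $v$ lies over a circle, then $\rho\to0$ uniformly along the orbit segments of the $v_n$, because $(\log\rho)'$ is bounded. The error terms in \eqref{eq:blow} then tend to zero uniformly, and Gronwall's inequality applies.
\end{proof}

\subsection{Proof of hyperbolicity}

\begin{lemma}\label{le:hyp}
If $f$ is close enough to $f_0$ in $C^\infty$, no non-zero vector over $\hat\Sigma$ has a bounded orbit under $L^\tau_f$.
\end{lemma}

\begin{proof}
\emph{The circles.} When $R=0$, the equations for $a,b,\bar\xi,\bar\eta$ do not involve $\rho$. So an orbit over a circle is represented by a non-zero maximal solution of
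\begin{equation}\label{eq:cusp}
\ddot x=x^2,\qquad y=\dot x,
\end{equation}
together with a solution of $\ddot\xi=2x\xi$. Here the independent variable is called $t$. We have $\|v\|\ge\rho^{1/2}|\xi|$. Let $e=\frac12y^2-\frac13x^3$.

If $e=0$, then after a shift of time $x=6/t^2$, on $t>0$ or on $t<0$. Here $\rho$ is a multiple of $1/|t|$ and $\xi=c_1t^{-3}+c_2t^4$. So $\|v\|$ is unbounded unless $c_1=c_2=0$.

If $e\ne0$, the solution exists on a finite interval $(t_-,t_+)$. At both ends $\rho\to\infty$, $x\sim6(t-t_\pm)^{-2}$ and $y\sim-12(t-t_\pm)^{-3}$. The functions $y$ and $2x+ty$ solve the variational equation, and their Wronskian is $6e\neq0$. Hence
\[
\xi=c_1y+c_2(2x+ty)=(c_1+c_2t_\pm)\,y+O\big((t-t_\pm)^{-2}\big).
\]
If $\|v\|$ is bounded, then $c_1+c_2t_+=c_1+c_2t_-=0$, and again $c_1=c_2=0$.

\smallskip
\emph{The model over $U$.} Let $f=f_0$. Over $P$, a vector of $N$ is a normal Jacobi field, described by its value $J$ and its derivative $J_\ell$ with respect to arc length $\ell$. Put $Q=JJ_\ell$. By (M1), in the interior of $P$,
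\begin{equation}\label{eq:Q}
dQ/d\ell=J_\ell^2-KJ^2>0\qquad\text{for non-zero vectors.}
\end{equation}

We compute $Q$ near the boundary of an end, omitting the constant factor due to $\lambda$. Let $c=p_\theta\ne0$ and let $(\delta s,\delta p)$ be a variation at fixed $\theta$. Then $|J|=|c\,\delta s|$, $d\ell=(F/c)\,d\theta$, $ds/d\theta=p/c$ and $c^2=F-p^2$. This gives
\begin{equation}\label{eq:Qend}
Q=\delta s\,\delta p-\frac{pF'(s)}{2F(s)}\,\delta s^2 .
\end{equation}
Near $\Gamma$ we have $pF'(s)=O(\rho^7)$. It follows that
\begin{equation}\label{eq:Qbound}
|Q(v)|\le C\|v\|^2\qquad\text{at all points of $U$ lying over $P$.}
\end{equation}

On $s=0$ one has $F'=0$. In the coordinates $(\theta,c)$ of this section, \eqref{eq:Qend} becomes $Q=\delta\theta\,\delta c$, and by continuity this holds for $c=0$ too. By Lemma~\ref{le:end}, a passage through the end adds $\Delta'(c)\,\delta c^2\ge0$ to $Q$. So along any orbit $Q$ is non-decreasing on the set of times spent over $P$. By the same lemma this set is unbounded in both directions, and every orbit in $U$ meets the interior of $P$.

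Suppose that a non-zero $v$ over $U$ has a bounded orbit. By \eqref{eq:Q}, $Q$ takes a non-zero value along it. Assume that this value is positive; otherwise argue in backward time. Take times $\tau_n\to\infty$ at which the orbit is over $P$. By monotonicity and \eqref{eq:Qbound}, $\|L^{\tau_n}v\|$ is bounded away from zero. A subsequence converges to a vector $v_\infty\neq0$ with bounded orbit. By the first part of the proof, $v_\infty$ lies over $U$.

The orbit of $v_\infty$ has an arc in the interior of $P$, on which $Q$ gains some amount $2\delta>0$. Then $Q$ gains at least $\delta$ on infinitely many disjoint arcs of the orbit of $v$. This contradicts \eqref{eq:Qbound}.

\smallskip
\emph{Nearby systems.} If the lemma were false, there would be functions $f_n\to f_0$ and vectors $v_n$ with $\|v_n\|\ge\frac12$ and $\sup_\tau\|L^\tau_{f_n}v_n\|\le1$. By Lemma~\ref{le:cont}, a limit point of the $v_n$ would have a bounded orbit for the model.
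\end{proof}

A neighbourhood of $f_0$ in $C^\infty(M)$ contains all the smooth functions of some $C^r$ neighbourhood. This determines $r$ and $\mathcal N$ in Theorem~\ref{th:crit}. We take $\mathcal N$ so small that the geodesic of (M3) persists, and stays away from the projection of $\Gamma$.

Lemmas~\ref{le:SS} and~\ref{le:hyp} give a continuous hyperbolic splitting $N=E^s\oplus E^u$ over $\hat\Sigma$. In particular all periodic orbits in $U$ are hyperbolic. To return to the original time we need contraction in the stronger norm $\|v\|_*=\rho^{-3/2}\|v\|$.

\begin{lemma}\label{le:star}
There is $\nu>0$ such that $\|L^\tau v\|_*\le Ce^{-\nu\tau}\|v\|_*$ for all $v\in E^s$ over $U$ and all $\tau\ge0$. The same holds for $E^u$ in backward time.
\end{lemma}

\begin{proof}
Let $\chi$ be the derivative of $\log\|L^\tau v\|$ at $\tau=0$, for $v\in E^s$. By \eqref{eq:blow}, both $\chi$ and $(\log\rho)'$ are continuous functions on $\hat\Sigma$. We must bound the integrals of $\chi_*=\chi-\frac32(\log\rho)'$ along orbits. By the Krylov--Bogolyubov argument, it is enough to show that $\chi_*$ has negative mean for every ergodic invariant probability measure on $\hat\Sigma$. We know that $\chi$ has negative mean.

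If the measure is carried by $U$, the mean of $(\log\rho)'$ is zero by recurrence, and we are done. Suppose that it is carried by a circle. The orbits of \eqref{eq:cusp} with $e\ne0$ tend, in the circle, to the two equilibria given by $x=6/t^2$. So the measure sits at one of them. For the branch $t<0$, $\rho$ increases, and $\chi_*<\chi<0$. For the branch $t>0$, the direction $E^s$ is spanned by $\xi=t^{-3}$. Then $\|v\|_*$ is a multiple of $t^{-2}$, while $\tau$ is a positive multiple of $\log t$. Thus $\chi_*<0$ there too.

The proof for $E^u$ is symmetric.
\end{proof}

\subsection{Proof of the Bernoulli property}

Fix a Riemannian metric on $\Sigma$ and write $|\cdot|$ for the norms it induces. Near $\Gamma$ one has $\|v\|_*^2=\rho^{-2}\xi^2+\rho^{-4}\eta^2$. Hence $|v|\le C\varrho\,\|v\|_*$ on $N|_U$. Let $v\in E^s$ be a vector at $z\in U$, and let $v_t$ be its image at the original time $t$. Lemma~\ref{le:star} gives
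\begin{equation}\label{eq:int}
|v_t|+\int_t^\infty|v_{t'}|\,dt'\le Ce^{-\nu\tau(z,t)}\|v\|_* .
\end{equation}

\emph{Stable directions.} Choose a smooth $1$-form $\beta$ on $\Sigma$ with $\beta(X)=1$. Its Lie derivative $\mathcal L_X\beta$ vanishes on $X$, so it is a bounded form on $N$. Lift $v$ to the tangent vector $\tilde v$ determined by
\[
\beta(\tilde v)=-\int_0^\infty(\mathcal L_X\beta)(v_t)\,dt .
\]
By \eqref{eq:tau} and \eqref{eq:int} the integral converges locally uniformly. So the lifts form a continuous invariant line field $E^{ss}$ on $U$, and
\begin{equation}\label{eq:ss}
|D\phi^t\tilde v|\le Ce^{-\nu\tau(z,t)}\|v\|_*\qquad(t\ge0).
\end{equation}
In the same way we obtain $E^{uu}$. The three line fields $E^{ss}$, $E^{uu}$ and $\R X$ are independent at every point of $U$.

Since $\varrho>0$ almost everywhere, Birkhoff's theorem shows that $\tau(z,t)/t$ has a positive limit for almost every $z$. So the Lyapunov exponents transversal to the flow are non-zero, and (P1)--(P3) apply.

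Take such a point $z$, and let $\gamma\subset U$ be any compact integral arc of $E^{ss}$ through it. Such arcs exist by Peano's theorem. By \eqref{eq:tau} and \eqref{eq:ss}, the length of $\phi^t\gamma$ tends to zero. As $\varrho$ is uniformly continuous, $\tau(z',t)/t$ tends to the same positive limit uniformly in $z'\in\gamma$. Then \eqref{eq:ss} shows that $\phi^t\gamma$ shrinks exponentially fast. Hence $\gamma$ is an arc of $W^s(z)$. The same holds for $E^{uu}$ and $W^u(z)$. In particular, the stable and unstable curves of almost all points have uniform size on compact subsets of $U$.

\smallskip
\emph{Eigenfunctions are continuous.} Let $\psi\in L^2$ satisfy $\psi\circ\phi^t=e^{i\omega t}\psi$. For a continuous function $u$, the averages
\[
\frac1T\int_0^Te^{-i\omega t}\,u\circ\phi^t\,dt
\]
converge almost everywhere, as $T\to\pm\infty$, to the projection of $u$ on the eigenspace. The forward limit is constant on stable curves and the backward limit on unstable curves. Let $u$ tend to $\psi$ in $L^2$. We obtain an invariant set $Z\subset U$ of full measure on which $\psi$ satisfies the eigenvalue equation and is constant along stable and unstable curves. We may assume that the previous paragraph applies to all points of $Z$. Let $Z'$ be the set of $z\in Z$ such that almost every point of $W^u(z)$ lies in $Z$. It has full measure by (P2).

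Take $z,z'\in Z'$ in a small ball of $U$, and integral arcs $\gamma,\gamma'$ of $E^{uu}$ through them which cross a larger ball. The three line fields are continuous and independent. So from each $z_1\in\gamma\cap Z$ near $z$ one reaches a point $z_2\in\gamma'$ by following an integral arc of $E^{ss}$ and then the flow for a time $t$, with $|t|\le C\operatorname{dist}(z_1,z')$. By (P2), $z_2\in Z$ for almost every $z_1$. Then
\[
\psi(z')=\psi(z_2)=e^{i\omega t}\psi(z_1)=e^{i\omega t}\psi(z).
\]
Thus $|\psi(z')|=|\psi(z)|$. Letting $z_1\to z$ we also get
\[
|\psi(z')-\psi(z)|\le C\,|\omega|\,|\psi(z)|\operatorname{dist}(z,z').
\]
So $\psi$ agrees almost everywhere with a continuous function on $U$. Since $U$ is connected, this function has constant modulus, and it is constant if $\omega=0$. This proves ergodicity.

\smallskip
\emph{There are no other eigenvalues.} Suppose that $\psi\neq0$. We may take $\psi$ continuous on $U$ with $|\psi|=1$, and then the eigenvalue equation holds everywhere on $U$. Let $(q(t),p(t))$ be the periodic orbit which continues the geodesic of (M3), and let $T$ be its period. Rotating the momentum gives the loops
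\[
t\mapsto(q(t),e^{i\vartheta}p(t)),\qquad0\le\vartheta\le\pi .
\]
They all lie in $U$, so $\psi$ has the same degree on all of them. For $\vartheta=0$ the degree is $\omega T/2\pi$. For $\vartheta=\pi$ the loop is an orbit run backwards, and the degree is $-\omega T/2\pi$. Hence $\omega=0$.

All eigenfunctions are therefore constant, and by (P3) the flow is Bernoulli. This completes the proof of Theorem~\ref{th:crit}. \qed

\section{Results}\label{sec:results}

We now solve the equations $\mu_j=0$. Both applications use the fact that the energy unfolds the parabolic orbit of a cap.

\begin{lemma}\label{le:energy}
If the $j$-th end is a cap, then $\partial\mu_j/\partial E<0$ at the model.
\end{lemma}

\begin{proof}
Differentiating in $E$ corresponds to $\delta f=2$, that is, to $\delta F=2\lambda^{-1}|dz/dw|^2$. Choose the sign of $\theta$ so that $z$ is a holomorphic function of $\zeta=e^{-w}$ near the closed unit disc; on the torus we lift $z$ to the plane. Write $z=\sum_{n\ge0}a_n\zeta^n$. Then
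\[
\int_0^{2\pi}|dz/dw|^2\,d\theta=2\pi\sum_{n\ge1}n^2|a_n|^2e^{-2ns}.
\]
The derivative of this expression at $s=0$ is negative, and we conclude by \eqref{eq:dmu}.
\end{proof}

\subsection{Polynomial wells}

Let $\mathcal P_d$ be the space of real polynomials in $(q_1,q_2)$, of degree at most $d$, which are invariant under the symmetries of the square.

\begin{theorem}\label{th:poly}
For every sufficiently large even $d$ there is a non-empty smooth hypersurface $\mathcal H\subset\mathcal P_d$ with the following property. Each $V\in\mathcal H$ has degree $d$, tends to $+\infty$ at infinity, and has a regular value $E$ such that, for the system \eqref{eq:ham},
\begin{enumerate}
\item the level $\{H=E\}$ is diffeomorphic to $S^3$;
\item this level is Bernoulli;
\item it contains no invariant two-dimensional torus and no elliptic periodic orbit. Ten of its periodic orbits are parabolic and all the others are hyperbolic.
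\end{enumerate}
\end{theorem}

\begin{proof}
Let $f_0$ be the model well and put $V_0=-f_0/2$, so that the model is the level $E=0$ of $V_0$. Write $M=\{|q|\le R_0\}$.

Consider $G$-invariant functions $f$ near $f_0$. The symmetries, together with time reversal, permute the parabolic orbits near the four caps. So the four conditions $\mu_j(f)=0$ for the caps are equivalent. Only two equations remain, which we write $\mu_{\rm cap}=\mu_{\rm wall}=0$.

Their differentials are independent on invariant functions. To see this, apply \eqref{eq:dmu} to a variation supported near $s=0$ with $\delta F=s$ for small $s$, first at the wall alone and then at the four caps alone. Invariant polynomials are $C^r$-dense among invariant smooth functions on any disc centred at the origin. So we can fix invariant polynomials $W_1,W_2$ on whose span the differential of $(\mu_{\rm cap},\mu_{\rm wall})$ at $f_0$ is invertible.

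By the implicit function theorem, for every invariant $W$ close enough to $V_0$ in $C^r(M)$ there are small numbers $a_1,a_2$ such that
\[
V=W+a_1W_1+a_2W_2
\]
satisfies both equations at $E=0$. These numbers tend to zero as $W\to V_0$. We choose
\[
W=W_0+\big(|q|/(R_0+1)\big)^d ,
\]
where $W_0$ is a fixed invariant polynomial very close to $V_0$ in $C^r(\{|q|\le R_0+2\})$, and $d$ is large and even.

The last term tends to zero in $C^r(M)$ as $d\to\infty$, so the correction is possible for all large $d$. On $R_0\le|q|\le R_0+2$ we have $V>0$, because $V_0>0$ there. On $|q|\ge R_0+2$ the last term dominates $W_0$, $W_1$ and $W_2$ when $d$ is large. Thus $V\in\mathcal P_d$, its leading form is positive definite, and $\{V\le0\}$ is a disc inside $M$ with regular boundary. These properties are open in $(V,E)\in\mathcal P_d\times\R$. They give (1).

Now let $(V,E)$ vary near the pair just found. We may assume that this pair is so close to the model that $\partial_E\mu_{\rm cap}\neq0$, by Lemma~\ref{le:energy}, and that the two differentials are still independent. The equation $\mu_{\rm cap}=0$ determines $E=E(V)$. The function $V\mapsto\mu_{\rm wall}(2(E(V)-V))$ is smooth on an open subset of $\mathcal P_d$ and has non-zero differential. Let $\mathcal H$ be its zero set.

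Theorem~\ref{th:crit} gives (2) and the assertions on periodic orbits. An invariant torus would divide $S^3$ into two invariant open sets, which ergodicity excludes.
\end{proof}

\subsection{Periodic potentials}

\begin{theorem}\label{th:torus}
There is a non-empty open set $\mathcal V\subset C^\infty(\T^2)$ such that every $V\in\mathcal V$ has a Bernoulli energy level $\{H=E(V)\}$, with $E(V)>\max V$ depending continuously on $V$. In particular, for every large $d$ this holds on a non-empty open set of trigonometric polynomials of degree at most $d$.
\end{theorem}

\begin{proof}
The periodic model has one end, which is a cap. By Lemma~\ref{le:energy} and the implicit function theorem, the equation $\mu_1(2(E-V))=0$ has a solution $E=E(V)$ near $0$ for every $V$ near $-f_0/2$. Theorem~\ref{th:crit} applies to it. The last assertion follows from the density of trigonometric polynomials.
\end{proof}

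\subsection{Final remarks}

\begin{remark}
The ergodic levels are limits of levels with elliptic orbits. By Lemma~\ref{le:energy}, $\mu_j>0$ at a cap when the energy is slightly lowered. The function $g$ of Section~\ref{sec:par} then has two simple zeros, and by \eqref{eq:trace} one of them is an elliptic periodic orbit. So in Theorem~\ref{th:torus} the energy has to depend on the potential.
\end{remark}

\begin{remark}
The symmetry in Theorem~\ref{th:poly} only reduces the number of equations. If $P$ has two holes instead of four and no symmetry is imposed, there are three equations. The same proof then gives a submanifold of codimension two in the space of all polynomials of degree at most $d$.
\end{remark}

\begin{remark}
The semiclassical ergodicity theorem of Helffer, Martinez and Robert \cite{HMR} assumes that the flow on a compact regular energy level is ergodic. Theorem~\ref{th:poly} provides operators $-\frac12\hbar^2\Delta+V$ on $\R^2$, with $V$ a polynomial, which satisfy this assumption.
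\end{remark}

\begin{remark}
The proof gives no explicit value of $d$, and it says nothing about the quartic wells themselves. It also leaves open whether a polynomial potential can be ergodic for a whole interval of energies, or with more than two degrees of freedom.
\end{remark}

\end{document}
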